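\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\bM{\mathbf{M}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{hypothese}[defin]{Hypothesis}
\theoremstyle{plain}
\newtheorem{theor}[defin]{Theorem}
\newtheorem{lemm}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
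\theoremstyle{remark}
\newtheorem{rema}[defin]{Remark}

\begin{document}

\title{On the coherent cohomology of PEL Shimura varieties\\ at primes of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Congruences between automorphic forms are studied on integral models of Shimura varieties. A basic question about such a model is whether the forms on its special fiber lift to characteristic zero, and this is governed by higher coherent cohomology. At large primes of good reduction, Lan and Suh proved vanishing and lifting theorems in sufficiently regular weights (\cite{LS11,LS13}; see also \cite{GM,Ale} for Siegel varieties). Their method goes back to Deligne and Illusie \cite{DI}, and it needs a smooth special fiber which lifts to the Witt vectors of length two.

At the other primes one has the parahoric models of Rapoport and Zink \cite{RZ} and the splitting models of Pappas and Rapoport \cite{PR}. Bijakowski and Hernandez showed in \cite{BH1} that the latter are smooth outside the ramified unitary case, called (AR). In \cite{BH2} they described the singular special fiber of the (AR) case, studied $H^0$ on its components, and raised the problem of vanishing for higher cohomology and more general weights. To our knowledge, apart from Lan's vanishing theorem relative to the minimal compactification \cite{Lan18}, the only general result on these models is Serre's theorem, whose bound depends on the variety in an unknown way.

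In this article we prove a vanishing theorem for all Pappas-Rapoport models of type A or C at odd primes, and another for parahoric models. The bound on the weight is explicit, and is independent of the prime, the discriminant and the level. We also show that the theorem of Lan and Suh, with its original range of weights, is false at ramified primes, however large.

Consider a PEL datum of type A or C, given by a simple $\QQ$-algebra $B$ with involution, of degree $n$ over its center $F$, and a $B$-module $V$. Let $p$ be an \emph{odd} prime such that $B\otimes\QQ_p$ is a product of matrix algebras over fields. Let $d\geq1$ be the dimension of the Shimura variety, and put
\[ g=\tfrac12\dim_\QQ V,\qquad m=\tfrac1n\dim_FV,\qquad N=5000\,(mgd)^2 .\]
We work over the ring of integers $O$ of a sufficiently large finite extension of $W(\FF)[1/p]$, where $\FF=\overline{\FF}_p$.

Let $\overline Y$ be a toroidal compactification of the Pappas-Rapoport model, with boundary $D$ (see Section \ref{sect:models}). Its definition involves an ordering of the embeddings $\sigma:O_F\to O$ which have a given reduction to $\FF$. Let $j(\sigma)\geq1$ be the position of $\sigma$ in this ordering, and let $e=\max j(\sigma)$. The Hodge bundle is filtered, with one graded piece $\cV_\sigma$ for each $\sigma$, of rank $d_\sigma$. A weight is a family $\kappa=(\kappa_{\sigma,1}\geq\dots\geq\kappa_{\sigma,d_\sigma})_\sigma$ of integers, and it defines a vector bundle $\omega^\kappa$. Let $\mathcal C$ be the cone of weights such that
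\begin{itemize}
\item $\kappa_{\sigma,i}\leq\kappa_{\sigma',i'}$ whenever $\sigma,\sigma'$ have the same reduction and $j(\sigma)<j(\sigma')$,
\item $\max\kappa_{\sigma,i}\leq p\min\kappa_{\sigma,i}$.
\end{itemize}
Finally let $\delta$ be the weight $\delta_{\sigma,i}=4(e+j(\sigma))$.

\begin{theor}\label{thm:PR}
For every $\kappa\in N\delta+\mathcal C$ and every $i>0$,
\[ H^i(\overline Y_\FF,\omega^\kappa(-D))=0\qquad\text{and}\qquad H^i(\overline Y,\omega^\kappa(-D))=0 .\]
In particular every cusp form of weight $\kappa$ on $\overline Y_\FF$ lifts to characteristic zero.
\end{theor}

There is no restriction on the ramification of $p$ in $F$. For instance, let $F$ be quadratic imaginary and ramified at $p$. A weight is then a pair $(k_1\geq\dots\geq k_a;\ \ell_1\geq\dots\geq\ell_b)$, attached to the sheaves $\omega_1$ and $\omega/\omega_1$ of \cite{BH2}. The cone is given by $k_1\leq\ell_b$ and $\ell_1\leq pk_a$, and $\delta=(12,\dots,12;16,\dots,16)$.

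Parallel weights are better treated on the model without filtration, and there we can allow any parahoric level. Let $S_{\mathfrak L}$ be the flat model attached to a self-dual multichain of lattices $\mathfrak L$. Let $\lambda$ be the product of the Hodge line bundles along the chain (Definition \ref{def:S}); for a single self-dual lattice, $\lambda=\det\omega_A$.

\begin{theor}\label{thm:par}
Assume that the special fiber of the local model of $S_{\mathfrak L}$ is Frobenius split. This holds as soon as the primes of type (AR), if there are any, are tamely ramified over $\QQ$. Then for every $k\geq N$, the sheaf $\lambda^k(-D)$ has no higher cohomology on $\overline S_{\mathfrak L}$ or on its special fiber. In particular every cusp form of parallel weight $k\geq N$ modulo $p$ lifts to characteristic zero.
\end{theor}

In characteristic zero, vanishing starts just above the weight of the canonical bundle. By Deligne-Illusie, the same holds for proper varieties at good primes $p\geq d$. The next result shows that a further shift is unavoidable at ramified primes, even on smooth proper models.

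\begin{theor}\label{thm:fail}
Let $p>10^5$, and let $F$ be the compositum of $\QQ(\sqrt p)$ with a quadratic imaginary field in which $p$ splits. Let $Y$ be the smooth projective Pappas-Rapoport model of signatures $(0,4)$ and $(2,2)$. Its canonical bundle is the square of an ample automorphic line bundle $L$, and
\[ H^1(Y_\FF,L^3)\neq0 .\]
Moreover some section of $L^3$ on $Y_\FF$ does not lift to $Y$.
\end{theor}

The first two theorems follow from a statement purely in characteristic $p$ (Theorem \ref{thm:main}). It concerns a variety with a torsor which maps smoothly to a Frobenius split scheme. We factor a large power of Frobenius through the local model, and we descend the vanishing of cohomology in three steps. These deal with the relative Frobenius, the Frobenius of the local model, and the Frobenius kernel of the group. Each step introduces only representations of the group, whose weights can be bounded, and so the singularities do no harm. The proof of Theorem \ref{thm:fail} uses the uniformity of this statement, since the variety changes with $p$.

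Several ingredients are borrowed. The combination of Frobenius with Fujita's theorem is in the spirit of \cite{Ara}. The use of Steinberg modules is classical in the theory of good filtrations (\cite{Jan}). The perturbation of the boundary is due to Esnault and Viehweg \cite{EV}, and was used in \cite{LS11}. Lemma \ref{lem:slope} is an argument of R\"ossler \cite{Ros} and Yuan \cite{Yuan}. The link between the (AR) case and the singularities of Chai and Norman \cite{CN} comes from \cite{BH2}. Automorphic bundles on the smooth splitting models are also studied in \cite{SZ}.

We do not expect $N$ to be close to optimal, and we do not treat $p=2$ or type D.

\section{The integral models}\label{sect:models}

\subsection{Definition of the varieties}

Fix an order $O_B$, stable under the involution and maximal at $p$, and a neat level away from $p$. Let $F_0\subseteq F$ be the field fixed by the involution. A prime of $F_0$ above $p$ has type (C) if $F=F_0$. Otherwise it has type (AL), (AU) or (AR) according as it is split, inert or ramified in $F$.

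Let $\mathfrak L$ be a self-dual multichain of $O_B$-lattices in $V\otimes\QQ_p$. The moduli scheme of \cite[Chapter 6]{RZ} carries abelian schemes $A_\Lambda$ for $\Lambda\in\mathfrak L$. We call \emph{linear datum} the collection of the $H^1_{dR}(A_\Lambda)$, with their $O_B$-actions, transition maps, pairings, and subbundles $\omega_{A_\Lambda}$. Without the subbundles, it is \'etale locally isomorphic to a standard object, whose group of isometries $\cG$ is smooth and affine over $O$ (\cite[Theorem 3.16]{RZ}, \cite[\S2]{Pap}).

Each chain of $\mathfrak L$ has at most $m$ homothety classes. Choose $\Lambda_1,\dots,\Lambda_h\in\mathfrak L$, with $h\leq m$, whose components represent all these classes.

\begin{defin}\label{def:S}
We denote by $S_{\mathfrak L}$ the closure of the generic fiber in this moduli scheme over $O$, and we set $\lambda=\bigotimes_{i=1}^h\det\omega_{A_{\Lambda_i}}$.
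\end{defin}

Suppose now that $\mathfrak L$ is generated by one self-dual lattice. By Morita equivalence $\omega_A=\omega^{\oplus n}$, and $\omega=\bigoplus_c\omega_c$, where $c$ runs over the homomorphisms $O_F\to\FF$. Order the embeddings lifting each $c$ compatibly with an ordering of the embeddings of $F_0$. In particular, conjugate embeddings are adjacent in type (AR).

\begin{defin}
The Pappas-Rapoport model $Y$ parametrizes in addition a filtration of each $\omega_c$, compatible with the polarization, whose graded piece number $j(\sigma)$ is a vector bundle $\cV_\sigma$ on which $O_F$ acts by $\sigma$. Its rank $d_\sigma$ is given by the signature.
\end{defin}

We refer to \cite{BH1} and \cite[\S5]{BH2} for the details. It is proved there that $Y$ and its local model are flat and normal, with reduced special fibers. For $Y$, we include the filtrations in the linear datum.

For $S=S_{\mathfrak L}$ or $S=Y$, Grothendieck-Messing theory gives the local model diagram
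\begin{equation}\label{eq:diagram}
S\longleftarrow\widetilde S\longrightarrow\bM .
\end{equation}
The first map is a $\cG$-torsor, and the second is smooth and equivariant.

\begin{rema}\label{rem:split}
A scheme over $\FF$ is \emph{Frobenius split} if $\cO\to\Fr_*\cO$ has a retraction; it is then reduced. The local model of $S_{\mathfrak L}$ is a product over the primes of $F_0$ above $p$. The special fiber of a factor is a reduced union of Schubert varieties in types (C), (AL) and (AU) by \cite{PR}, and in the tame (AR) case by \cite{PZ}. These Schubert varieties are compatibly split (see \cite{PZ,FHLR}). This justifies the second sentence of Theorem \ref{thm:par}.
\end{rema}

From now on we consider $S_{\mathfrak L}$ only when $\bM_\FF$ is Frobenius split. Then $S_{\mathfrak L}$ and $\bM$ are normal.

Let $H_i$ be the representation of $\cG_\FF$, of dimension $2g$, corresponding to $H^1_{dR}(A_{\Lambda_i})$. Then $\cG_\FF$ is a closed subgroup of $\prod\GL(H_i)$. For $S_{\mathfrak L}$, the scheme $\bM_\FF$ is closed in $\prod\Gr(g,H_i)$. We call a group \emph{classical of size at most $m$} if it is a product of groups $\GL_a$, $\mathrm{Sp}_a$, $\mathrm{SO}_a$ with $a\leq m$. We omit $\mathrm{SO}_1$ and count $\mathrm{SO}_2$ as $\GL_1$.

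\begin{lemm}\label{lem:group}
The group $\pi_0(\cG_\FF)$ is a $2$-group, and the reductive quotient of $\cG_\FF^\circ$ is classical of size at most $m$. The standard representation of each factor and its dual are quotients of $\bigoplus H_i$, and each of them has multiplicity at most $2g/m$ in every $H_i$.
\end{lemm}

\begin{proof}
This is the usual description of the stabilizer of a self-dual chain (\cite{BT}, \cite[Appendix to Chapter 3]{RZ}). The group acts on the graded pieces of the chains, which have dimension at most $m$ after Morita equivalence, and the kernel is its unipotent radical. Two pieces exchanged by duality give a general linear group. A self-dual piece gives a symplectic or an orthogonal group. Each piece is a quotient of some $H_i$, and occurs at most $ne\leq 2g/m$ times in every $H_i$.
\end{proof}

\subsection{The boundary}

Let $\overline S$ be Lan's toroidal compactification of $S$, for a smooth projective cone decomposition without self-intersections. We use the following properties, from \cite[Theorem 6.1]{Lan17} and \cite[\S3]{Lan18}.

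\begin{itemize}
\item[(T1)] The scheme $\overline S$ is projective and flat over $O$, and its boundary is a sum $D=\sum D_i$ of Cartier divisors. The $A_\Lambda$ extend to semi-abelian schemes. The linear datum extends, and in characteristic zero it is the canonical extension.
\item[(T2)] The completed local ring at a point $x\in D(\FF)$ has the form $R_0[[t_1,\dots,t_l]]$, where the $D_i$ through $x$ are cut out by distinct variables. Over this ring the linear datum is pulled back from $R_0$.
\item[(T3)] For suitable positive integers $c$ and $c_i$, the bundle $\lambda^c(-\sum c_iD_i)$ is ample on $\overline S_{\mathfrak L}$, and the bundle $\bigotimes_\sigma(\det\cV_\sigma)^{c+j(\sigma)}(-\sum c_iD_i)$ is ample on $\overline Y$.
\end{itemize}

In (T2), $R_0$ is a completed local ring of the base of the torus torsor in the boundary chart. Let us recall why the linear datum descends to it. The de Rham cohomology of the degenerating family is the de Rham realization of its $1$-motive (\cite[III.9]{FC}, \cite[\S1]{MP}). A torus has no nonzero homomorphism to, and no nontrivial extension by, $\mathbb G_a$. So this realization depends only on the semi-abelian part and on the map from the lattice to the abelian part, and both are defined over $R_0$. For $Y$, the filtrations descend as well, since after inverting $p$ they are determined by the action of $F$.

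Property (T3) holds because $\overline S_{\mathfrak L}$ is a normalized blow-up of the minimal compactification along an ideal supported on the boundary, and $\overline Y$ is finite over a flag bundle on such a blow-up.

\begin{prop}\label{prop:KS}
The diagram \eqref{eq:diagram} extends to $\overline S$. The extended map $\widetilde S\to\bM$ is smooth, $D$ has strict normal crossings relative to $\bM$, and there is an equivariant isomorphism
\[ \Omega^1_{\widetilde S/\bM}(\log D)\simeq(\Lie\cG)^\vee\otimes\cO_{\widetilde S}.\]
\end{prop}

\begin{proof}
Take $x$ as in (T2), and let $U$ be the complement of $D$ in $\Spec R_0[[t_1,\dots,t_l]]$. The map $U\to\Spec R_0$ is faithfully flat. Hence, by descent, the linear datum over $R_0$ defines a map $\Spec R_0\to[\bM/\cG]$. The composite $U\to S\to[\bM/\cG]$ is a regular morphism, so by descent again $\Spec R_0\to[\bM/\cG]$ is regular. The same then holds for $\Spec R_0[[t_1,\dots,t_l]]$ and for all its coordinate subspaces. This proves everything except the last assertion.

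The Gauss-Manin connection defines an equivariant map
\[ \theta:(\Lie\cG)^\vee\otimes\cO\longrightarrow\Omega^1_{\widetilde S/\bM}(\log D)\]
over the union of $S$ and the generic fiber of $\overline S$. By Grothendieck-Messing, a first order deformation of a point of $\widetilde S$ above $S$ consists of a deformation of the filtrations inside the constant module, together with a change of trivialization $\xi\in\Lie\cG$. Its image in $\bM$ is constant exactly when the filtrations are moved by $-\xi$. So $\theta$ is an isomorphism over $S$. On the generic fiber it is an isomorphism because the logarithmic Kodaira-Spencer map is one (\cite[Theorem 6.4.1.1]{Lan13}). The remaining locus has codimension two in the normal scheme $\widetilde S$, and both sheaves are vector bundles. Hence $\theta$ extends to an isomorphism.
\end{proof}

\subsection{Geometry of the special fiber}

In this subsection $\bM$ is the local model of $Y$. We will not need $\bM_\FF$ to be Frobenius split: a smooth map from a torsor over it to a split scheme is enough.

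Let $E=\FF^a$. Let $M_a$ be the scheme of pairs of Lagrangian subspaces $(L,L')$ of $E\oplus E^\vee$ such that
\[ \mathrm{pr}_E(L)\subseteq L',\qquad \mathrm{pr}_{E^\vee}(L')\subseteq L .\]
This is the special fiber of the local model of \cite{CN}. It is a reduced union of compatibly split Schubert varieties by \cite{Gor}, so it is Frobenius split. Let $P_a\subseteq\mathrm{Sp}(E\oplus E^\vee)$ be the stabilizer of $E^\vee$. It acts on $M_a$, in the natural way on $L$ and through its quotient $\GL(E)$ on $L'$. On the open subset where $L'$ is the graph of a symmetric map $T:E\to E^\vee$, each of the two conditions is equivalent to $T(E)\subseteq L$.

\begin{defin}
Let $G$ act on a scheme over $\FF$. An equivariant vector bundle is \emph{elementary of type $U$}, for a $G$-module $U$, if it has a filtration with graded pieces $U_i\otimes\cO$, where $U=\bigoplus U_i$. An equivariant vector bundle has \emph{type $(U',U'')$} if it has a filtration whose associated graded is $\Omega''/\Omega'$, where $\Omega'$ is a subbundle of $\Omega''$ and these two are elementary of types $U'$ and $U''$.
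\end{defin}

To each embedding of $F_0$ we attach a group, a scheme, and two modules, as follows. In type A we write $(a,b)$ for the signature, and in type C we put $a=m/2$. We denote by $E$ and $E'$ the standard representations of the first and second general linear factors.
\[
\begin{array}{c|c|c|c|c}
\text{type}&\text{group}&\text{scheme}&U'&U''\\ \hline
\text{(C)}&\GL_a&\text{point}&0&\Sym^2E\oplus\Lie^\vee\\
\text{(AL), (AU)}&\GL_a\times\GL_b&\text{point}&0&(E\otimes E')\oplus\Lie^\vee\\
\text{(AR)}&P_a\times\GL_b\times\GL_b&M_a&\Sym^2E&(E\otimes E')\oplus\Lie^\vee
\end{array}
\]
Here $\Lie^\vee$ is the coadjoint representation. Let $G_1$ and $M$ be the products of these groups and schemes, and let $U'_1$ and $U''_1$ be the sums of these modules.

\begin{prop}\label{prop:tower}
There are a $\cG_\FF$-equivariant $G_1$-torsor $\widetilde\bM\to\bM_\FF$ and a smooth map $\widetilde\bM\to M$ which is $\cG_\FF$-invariant and $G_1$-equivariant. The bundle $\Omega^1_{\widetilde\bM/M}$ has type $(U_1',U_1'')$ for the group $\cG_\FF\times G_1$.
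\end{prop}

\begin{proof}
By \cite{BH1} and \cite[\S5]{BH2}, the scheme $\bM_\FF$ is a tower with one step for each embedding of $F_0$. At each step the previous choices determine a symplectic bundle $\cE$ with an action of $O_F$, and one chooses a stable Lagrangian $\cF\subseteq\cE$. We construct the torsor one step at a time, with a smooth map to the product of the previous stage and the scheme of the table. Composing these maps gives the result.

In type (C), the step is a Lagrangian Grassmannian, with cotangent bundle $\Sym^2\cF$, and $\cF=\cV_\sigma$. In types (AL) and (AU), it is a Grassmannian, with cotangent bundle $\cV_\sigma\otimes\cV_{\bar\sigma}$, and $\cF=\cV_\sigma\oplus\cV_{\bar\sigma}$. In these cases we take the torsor of bases of $\cV_\sigma$, respectively of $\cV_\sigma$ and $\cV_{\bar\sigma}$.

In type (AR), $\cE$ is locally free of rank $a+b$ over $\cO[\pi]/\pi^2$. The bundle $\cE[\pi]$ carries the perfect symmetric pairing $\{\pi x,\pi y\}=\langle\pi x,y\rangle$. Together with $\cF$, one chooses a subbundle $\cF_1\subseteq\cE[\pi]$ of rank $a$ with $\pi\cF\subseteq\cF_1\subseteq\cF$. The two bundles $\cV_\sigma$ of this step are $\cF_1$ and $\cF/\cF_1$. Let $\cF_2$ be the orthogonal of $\cF_1$ for $\{\ ,\ \}$; it is also the orthogonal of $\pi^{-1}\cF_1$ in $\cE$. The symplectic bundle $\mathcal W=\pi^{-1}\cF_1/\cF_2$ sits in an exact sequence
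\[ 0\longrightarrow\cE[\pi]/\cF_2=\cF_1^\vee\longrightarrow\mathcal W\overset{\pi}{\longrightarrow}\cF_1\longrightarrow0 .\]
Given $\cF_1$, the Lagrangians $\cF$ with $\pi\cF\subseteq\cF_1$ correspond to the Lagrangians $\cF/\cF_2$ of $\mathcal W$. The condition $\cF_1\subseteq\cF$ says that $\cF/\cF_2$ contains the image of the Gram map $T:\cF_1\to\cF_1^\vee$.

Let $\Gamma\to\Gr(a,\cE[\pi])$ be the $P_a$-torsor of symplectic isomorphisms $\mathcal W\simeq E\oplus E^\vee$ carrying $\cF_1^\vee$ to $E^\vee$. The Gram map gives a morphism $\Gamma\to\Sym^2E^\vee$. It is smooth relative to the previous stage. Indeed, for an injective matrix $x$ and $p$ odd, the map $\dot x\mapsto{}^t\dot xx+{}^tx\dot x$ is onto the symmetric matrices. By the above, the $P_a$-torsor over our step is the fiber product, over $\Sym^2E^\vee$, of $\Gamma$ and the open subset $\{(L,T)\}$ of $M_a$. So it is smooth over the product of $M_a$ and the previous stage. Its relative cotangent bundle is the cokernel of $\Sym^2E\otimes\cO\to\Omega^1_\Gamma$, where $\Omega^1_\Gamma$ is an extension of $(\Lie P_a)^\vee\otimes\cO$ by $\cF_1\otimes\cF_2$. It remains to add bases of $\cF_2$ and of $\cF/\cF_1$.
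\end{proof}

\section{Modular forms}

\subsection{Sheaves}

Let $\mathcal Fl\to\overline Y$ be the bundle of complete flags in all the $\cV_\sigma$. For a weight $\kappa$, let $L_\kappa$ be the tensor product of the graded lines raised to the powers $\kappa_{\sigma,i}$. The exponent $\kappa_{\sigma,1}$ is attached to the quotient line of $\cV_\sigma$, and $\kappa_{\sigma,d_\sigma}$ to the subline.

\begin{defin}
The sheaf $\omega^\kappa$ is the direct image of $L_\kappa$ on $\overline Y$. A cusp form of weight $\kappa$ is a section of $\omega^\kappa(-D)$.
\end{defin}

With this normalization, $(k,0,\dots,0)$ gives $\Sym^k\cV_\sigma$, and $(k,\dots,k)$ gives $(\det\cV_\sigma)^k$.

\subsection{Positivity modulo $p$}

Let $C$ be a smooth projective connected curve over $\FF$. Recall that $\deg\omega_A\geq0$ for every semi-abelian scheme $A$ over $C$ (\cite[V.2]{FC}).

\begin{lemm}\label{lem:slope}
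Every quotient $Q$ of $\omega_A$ satisfies $(p-1)\deg Q\geq-\deg\omega_A$.
\end{lemm}

\begin{proof}
We may assume that $Q$ is locally free. After pulling back by a power of Frobenius, the Harder-Narasimhan factors of $\Lie A$ are strongly semistable (\cite[Theorem 2.7]{Lgr}). Let $\mathfrak a\subseteq\Lie A$ be the part with positive slopes, so that $-\deg Q\leq\deg\mathfrak a$. The $p$-th power map $\Fr^*\mathfrak a\to\Lie A/\mathfrak a$ vanishes, by comparison of slopes. So $\mathfrak a$ is the Lie algebra of a finite flat subgroup of height one. Let $A'$ be the quotient of $A$ by this subgroup. There is an exact sequence (\cite[\S2]{Yuan})
\[ 0\longrightarrow\mathfrak a\longrightarrow\Lie A\longrightarrow\Lie A'\longrightarrow\Fr^*\mathfrak a\longrightarrow0 .\]
Hence $0\leq\deg\omega_{A'}=\deg\omega_A-(p-1)\deg\mathfrak a$.
\end{proof}

\begin{cor}\label{cor:H}
Let $C\to\overline S_\FF$ be a morphism, and let $A=A_\Lambda$. Every quotient of the pullback of $H^1_{dR}(A)$ to $C$ has degree at least $-2\deg\omega_A$.
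\end{cor}

\begin{proof}
Such a quotient is an extension of a quotient of $\omega_{A^\vee}^\vee$ by a quotient of $\omega_A$. Put $x=\deg\omega_A$, which equals $\deg\omega_{A^\vee}$ by \cite[IX.2.4]{MB}. By the lemma, a subbundle of $\omega_{A^\vee}$ has degree at most $px/(p-1)$. So the quotient has degree at least $-(p+1)x/(p-1)\geq-2x$.
\end{proof}

\begin{prop}\label{prop:nef}
If $\kappa\in\mathcal C$, then $L_\kappa$ is nef on $\mathcal Fl_\FF$.
\end{prop}

\begin{proof}
Let $x=\min\kappa_{\sigma,i}$; we have $x\geq0$ since $x\leq px$. For every $t$, the first condition defining $\mathcal C$ shows that the lines with exponent at least $t$ are the graded pieces of a quotient $Q_t$ of $\omega$. By the second condition,
\[ L_\kappa=(\det\omega)^x\otimes\bigotimes_{t=x+1}^{px}\det Q_t .\]
Lemma \ref{lem:slope}, applied to $Q_t^{\oplus n}$, gives $(p-1)\deg Q_t\geq-\deg\omega$ on every curve. There are $(p-1)x$ values of $t$, so $\deg L_\kappa\geq0$.
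\end{proof}

The proof applies equally to any other filtration of the $\omega_c$ by subbundles.

\section{A vanishing theorem in characteristic $p$}

\subsection{Statement}

Let $G$ be a smooth connected affine group over $\FF$ whose reductive quotient $\overline G$ is classical of size at most $m$, with $m\geq2$. Fix a maximal torus and a Borel subgroup $B_G$. Write weights $\mu=(\mu_i)$ in the standard coordinates, and put $\|\mu\|=\max|\mu_i|$. For a $G$-module $U$ of finite dimension, set
\[ \|U\|=\max_\mu\|\mu\|,\qquad |U|=\max_i\sum_\mu|\mu_i| ,\]
where $\mu$ runs over the weights of $U$ with multiplicities.

Let $P\to X$ be a $G$-torsor, and write $\underline U$ for the bundle on $X$ associated with $U$. For $\nu$ dominant, let $\nabla(\nu)$ be the induced $\overline G$-module of highest weight $\nu$. Let $L_\nu$ be the line bundle on $Z=P/B_G$ with direct image $\underline{\nabla(\nu)}$. Its higher direct images vanish by Kempf's theorem. We call a sheaf \emph{acyclic} if it has no higher cohomology.

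\begin{hypothese}\label{hyp}
Let $d,s\geq1$ be integers.
\begin{enumerate}
\item The scheme $X$ is projective over $\FF$, of dimension $d$. It carries a sum $D=D_1+\dots+D_l$ of effective Cartier divisors, possibly empty, and a nef line bundle $\cL$. The bundle $\cL^c(-\sum c_iD_i)$ is ample for some positive integers $c$ and $c_i$.
\item For every dominant $\nu$, the bundle $L_\nu\otimes\cL^{\|\nu\|}$ is nef on $Z$.
\item The group $G$ is closed in a product $\prod\GL(H_i)$, with $|\bigoplus\End H_i|\leq s$. We are given a $G$-stable, Frobenius split, closed subscheme $M$ of a product $\prod\Gr(a_i,H_i)$.
\item There is a smooth equivariant map $P\to M$ relative to which $D$ has strict normal crossings. The bundle $\Omega=\Omega^1_{P/M}(\log D)$ has type $(U',U'')$, with $|U'|,|U''|\leq s$.
\end{enumerate}
\end{hypothese}

\begin{theor}\label{thm:main}
Assume Hypothesis \ref{hyp}. Let $\kappa$ be a dominant weight with $L_\kappa$ nef, let $\mathcal N$ be a nef line bundle on $X$, and let $W$ be a $G$-module. If
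\[ t\geq18m^2d\,(8ds+\|W\|),\]
then $\underline W\otimes\underline{\nabla(\kappa)}\otimes\mathcal N\otimes\cL^t(-D)$ is acyclic.
\end{theor}

For the proof we put
\[ \cE=\underline{\nabla(\kappa)}\otimes\mathcal N\otimes\cL^t,\qquad q=p^r,\qquad K=(8ds+\|W\|)\,q ,\]
and $\Fr$ now denotes the $q$-power Frobenius. Thus $K\geq q$ and $tq\geq18m^2dK$.

We will use the following observation twice. A surjection $\mathcal B\to\cO$ from a vector bundle gives a locally split resolution $\dots\to\mathcal B^{\otimes2}\to\mathcal B\to\cO\to0$. Since cohomology vanishes above degree $d$, a sheaf is acyclic as soon as its tensor products with $\mathcal B,\dots,\mathcal B^{\otimes d}$ are acyclic.

\subsection{Vanishing after Frobenius}

Let $\rho$ be half the sum of the positive roots, except that on a factor $\GL_a$ we take $(a-1,\dots,1,0)$. Then $\|\rho\|\leq m-1$.

\begin{lemm}\label{lem:simple}
There is an odd integer $u$ with $3K<u\leq9mK$ such that $\nabla((u-1)\rho)$ is simple.
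\end{lemm}

\begin{proof}
Consider the integers $u=vp^i$ with $v$ odd, and either $v=1$ or $vm\leq p$. By \cite[II.3.19]{Jan},
\[ \nabla((u-1)\rho)=\nabla((p^i-1)\rho)\otimes\nabla((v-1)\rho)^{(i)} .\]
The first factor is a Steinberg module. The module $\nabla((v-1)\rho)$ is simple, because its highest weight is zero or lies in the closure of the lowest alcove (\cite[II.5.6]{Jan}). So the product is simple, by Steinberg's tensor product theorem.

If $(v+2)m\leq p$, then $(v+2)p^i\leq3u$ is again such an integer. Otherwise $p^{i+1}<3mu$ is one. Thus the ratio of two consecutive such integers is at most $3m$, and the first one exceeding $3K$ works.
\end{proof}

\begin{prop}\label{prop:asympt}
There is a divisor $D^\flat=\sum b_iD_i$, with all $b_i\geq1$, such that the following holds for $r$ large. For every $G$-module $U$ with $\|U\|\leq K$, the bundle $\underline U\otimes\Fr^*\cE\otimes\cO(-D^\flat)$ is acyclic.
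\end{prop}

\begin{proof}
Let $Z^j$ be the $j$-fold fiber product of $Z$ over $X$. For $b$ large, the bundle
\[ \mathcal A_j=L_{2\rho}^{\boxtimes j}\otimes\big(\cL^c(-\textstyle\sum c_iD_i)\big)^b\]
is ample on $Z^j$ for all $j\leq4d$. By Fujita's theorem \cite{Fuj}, there is $a\geq1$ such that, for these $j$, the product of $\mathcal A_j^a$ with any nef line bundle is acyclic. Put $b_i=abc_i$. These choices do not depend on $r$.

By filtering $U$, we may assume that it is a $\overline G$-module. Let $\St=\nabla((q-1)\rho)$ and $\Sigma=\nabla((u-1)\rho)$, with $u$ as in Lemma \ref{lem:simple}. Both are simple, so their duals are again induced modules. The module $\Xi=\St\otimes\St^\vee\otimes\Sigma\otimes\Sigma^\vee$ surjects onto $\FF$. It therefore suffices to prove acyclicity after tensoring with $\underline\Xi^{\otimes j}$, for $1\leq j\leq d$.

We have $\nabla(\kappa)^{(r)}\otimes\St=\nabla(q\kappa+(q-1)\rho)$. For a weight $\mu$ of $U$, the pairing of $(u-1)\rho+\mu$ with a simple coroot is at least $u-1-2K\geq q$. So, by the tensor identity and Kempf's theorem, $U\otimes\Sigma$ is filtered by the $\nabla((u-1)\rho+\mu)$. It follows that $U\otimes\nabla(\kappa)^{(r)}\otimes\Xi^{\otimes j}$ is filtered by modules
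\[ \nabla(q\kappa+\nu_1)\otimes\nabla(\nu_2)\otimes\dots\otimes\nabla(\nu_{4j}).\]
Here each $\nu_i$ pairs to at least $q-1$ with every simple coroot, and
\[ \sum\|\nu_i\|\leq K+2d(m-1)(9m+1)K\leq18m^2dK-K\leq tq-q .\]
The cohomology of the corresponding graded piece is that of a line bundle on $Z^{4j}$. This line bundle is the product of $\mathcal A_{4j}^a$, of the nef bundle $(L_\kappa\otimes\mathcal N)^q$ pulled back from the first factor, and of
\[ \big(L_{\nu_1-2a\rho}\boxtimes\dots\boxtimes L_{\nu_{4j}-2a\rho}\big)\otimes\cL^{tq-abc}.\]
For $q$ large, the $\nu_i-2a\rho$ are dominant and the sum of their norms is at most $tq-abc$. So the last bundle is nef by Hypothesis \ref{hyp}(2), and the choice of $a$ gives the result.
\end{proof}

\subsection{Two representations}

Fix $r$ as in Proposition \ref{prop:asympt}, with moreover $q\geq b_i$ for all $i$. A prime on a scheme, group or sheaf now denotes its twist by the $q$-power automorphism of $\FF$. Thus we have $\FF$-morphisms $\Fr:M\to M'$ and $\Fr:G\to G'$. Let $G_r$ be the kernel of the latter. We regard every $G'$-object as a $G$-object, and norms are always computed for $G$.

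\begin{lemm}\label{lem:I}
There is a $G$-module $I$, injective over $G_r$, with $I^{G_r}\neq0$ and $\|I\|\leq sq$.
\end{lemm}

\begin{proof}
Take $I=\bigotimes\End(\St_i)$, where $\St_i$ is the $r$-th Steinberg module of $\GL(H_i)$. It is injective over the Frobenius kernel of $\prod\GL(H_i)$ by \cite[II.10.2]{Jan}, hence over the closed subgroup $G_r$. The identity is an invariant vector. The weights of $I$ are combinations of the positive roots of $\prod\GL(H_i)$ with coefficients in $[1-q,q-1]$, which gives the bound.
\end{proof}

Let $R$ be the $G$-submodule of $\Hom(\Fr_*\cO_M,\cO_{M'})$ generated by a splitting. The translates of a splitting are splittings. So evaluation at $1$ is a surjection of $G$-modules $\varepsilon:R\to\FF$.

\begin{lemm}\label{lem:R}
We have $\|R\|\leq sq$.
\end{lemm}

\begin{proof}
Let $\psi\in R$ be nonzero of weight $\chi$, and let $\gamma$ be plus or minus a coordinate cocharacter. As $M$ is reduced, $\psi$ induces a map $\Fr_*\cO_C\to\cO_{C'}$ on each irreducible component $C$. Choose $C$ for which this map is nonzero.

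Move the generic point of $C$ by $\gamma$, and take a standard affine chart of $\prod\Gr(a_i,H_i)$ containing its limit. The chart meets $C$. Its coordinates $z_j$ are eigenvectors, whose weights $\alpha_j$ occur among those of $\bigoplus\End H_i$, with multiplicities. If the limit is taken in the appropriate direction, every $z_j$ which is nonzero on $C$ satisfies $\langle\alpha_j,\gamma\rangle\geq0$. So all the weights of functions on this chart of $C$, or of $C'$, are nonnegative on $\gamma$.

On the chart, $\Fr_*\cO_C$ is generated by the monomials $\prod z_j^{n_j}$ with $n_j<q$. One of them has a nonzero image under $\psi$, and this image has weight $\chi+\sum n_j\alpha_j$. Hence
\[ \langle\chi,\gamma\rangle\geq-q\sum_j|\langle\alpha_j,\gamma\rangle|\geq-sq .\qedhere\]
\end{proof}

\subsection{Descent along Frobenius}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first move the boundary into $M$. Let $\widehat P\to P$ be the $\mathbb G_m^l$-torsor of trivializations of the $\cO(D_i)$. Put $\widehat G=G\times\mathbb G_m^l$ and $\widehat M=M\times\mathbb A^l$. The equations of the $D_i$ define an equivariant map $\widehat P\to\widehat M$. By Hypothesis \ref{hyp}(4) it is smooth, and its cotangent bundle is the pullback of $\Omega$. We let $\mathbb G_m^l$ act trivially on $G$-modules. The Frobenius of $\widehat P$ factors equivariantly as
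\[ \widehat P\overset{\alpha}{\longrightarrow}Q=\widehat P'\times_{\widehat M'}\widehat M\overset{\beta}{\longrightarrow}\widehat P' ,\]
where $\alpha$ is finite locally free and $\beta$ is finite.

Let $y_i$ be the coordinates of $\mathbb A^l$. Let $\cJ\subseteq\cO_Q$ and $\cJ_0\subseteq\cO_{\widehat P'}$ be the invertible ideals generated by $\prod y_i^{b_i}$ and $\prod y_i'$. As $b_i\leq q$, Frobenius maps $\cJ_0$ to $\beta_*\cJ$. The splitting of $\mathbb A^l$ which kills the monomials that are not $q$-th powers is equivariant. As $b_i\geq1$, it maps the ideal $(\prod y_i^{b_i})$ to $(\prod y_i')$. Combining it with the evaluation map $R\otimes\Fr_*\cO_M\to\cO_{M'}$, we get equivariant maps
\begin{equation}\label{eq:split}
R\otimes\cJ_0\longrightarrow R\otimes\beta_*\cJ\longrightarrow\cJ_0
\end{equation}
whose composite is $\varepsilon\otimes1$.

Let $\cF$ be a $\widehat G$-equivariant coherent sheaf on $\widehat P'$. The sheaf $(I\otimes\cF)^{\widehat G_r}$ is $\widehat G'$-equivariant, so it descends to $X'$. Define
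\[ \Phi^i(\cF)=H^i\big(X',(I\otimes\cF)^{\widehat G_r}\otimes\cE'\big).\]
The module $I$ is injective over $\widehat G_r=G_r\times\mu_q^l$. So the $\Phi^i$ form a cohomological functor, which vanishes for $i>d$. If $\cF_X$ is a sheaf on $X$ with pullback $\cF$ to $\widehat P$, then
\begin{equation}\label{eq:Phi}
\Phi^i(\beta_*\alpha_*\cF)=H^i(X,\underline I\otimes\cF_X\otimes\Fr^*\cE).
\end{equation}

\medskip\noindent
\emph{Step 1. If $\|U\|\leq(3ds+\|W\|)q$, then $\Phi^i(U\otimes\beta_*\cJ)=0$ for $i>0$.}

Let $\mathcal A=\alpha_*\cO$. The bundle $\mathcal A\otimes\mathcal A^\vee$ surjects onto $\cO_Q$. Its $j$-th tensor power is the direct image under $\alpha$ of
\[ (\alpha^*\mathcal A)^{\otimes(j-1)}\otimes(\alpha^*\mathcal A^\vee)^{\otimes j}.\]
This last bundle descends to a bundle $\mathcal B_j$ on $X$. By \eqref{eq:Phi}, it is enough to show that
\begin{equation}\label{eq:term}
\underline{U\otimes I}\otimes\mathcal B_j\otimes\Fr^*\cE\otimes\cO(-D^\flat)
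\end{equation}
is acyclic for $1\leq j\leq d$.

For a vector bundle $\cF$, let $T(\cF)$ be the quotient of $\Sym\cF$ by the $q$-th powers of the sections of $\cF$. The sheaf $\alpha^*\mathcal A$ is the structure sheaf of the Frobenius neighborhood of the diagonal in $\widehat P\times_{\widehat M}\widehat P$. It is filtered by the powers of the ideal of the diagonal, with associated graded $T(\Omega)$. Multiplication into the top degree gives $T(\Omega)^\vee=T(\Omega)\otimes(\det\Omega)^{1-q}$. A filtration of $\Omega$ induces one on $T(\Omega)$, with associated graded $T(\mathrm{gr}\,\Omega)$. Write $\mathrm{gr}\,\Omega=\Omega_2/\Omega_1$, with $\Omega_1$ and $\Omega_2$ the elementary bundles given by Hypothesis \ref{hyp}(4). Then $\mathcal B_j$ has a filtration with associated graded
\[ T(\Omega_2/\Omega_1)^{\otimes(2j-1)}\otimes(\det\Omega)^{j(1-q)}.\]

The algebra $T(\Omega_2)$ is locally free over $T(\Omega_1)$. So the bar complex is a left resolution of $T(\Omega_2/\Omega_1)$, with $T(\Omega_2)\otimes T(\Omega_1)^{\otimes i}$ in homological degree $i$. Take the tensor product of $2j-1$ such resolutions. Only the degrees at most $d-1$ matter, and in these degrees each term has at most $3d-2$ factors $T(\Omega_1)$ or $T(\Omega_2)$. Each factor is elementary, with a type of norm at most $sq$. The bundle $(\det\Omega)^{j(1-q)}$ comes from a character of norm at most $2dsq$.

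Thus, after tensoring with $U\otimes I$, all the terms that matter are filtered by bundles associated with modules of norm at most $\|U\|+5dsq\leq K$. Proposition \ref{prop:asympt} shows that \eqref{eq:term} is acyclic.

\medskip\noindent
\emph{Step 2. If $\|U\|\leq(2ds+\|W\|)q$, then $\Phi^i(U\otimes\cJ_0)=0$ for $i>0$.}

Put $U_j=U\otimes(\ker\varepsilon)^{\otimes j}$. For $j<d$, Step 1 applies to $U_j\otimes R$, by Lemma \ref{lem:R}. By \eqref{eq:split}, the map $\Phi^i(U_j\otimes R\otimes\cJ_0)\to\Phi^i(U_j\otimes\cJ_0)$ is therefore zero for $i>0$. So the connecting map
\[ \Phi^i(U_j\otimes\cJ_0)\longrightarrow\Phi^{i+1}(U_{j+1}\otimes\cJ_0)\]
is injective. After $d$ such injections we reach a degree greater than $d$.

\medskip\noindent
\emph{Step 3.} Let $J=I^{G_r}$. It is a nonzero $G'$-module with $\|J\|\leq sq$. For every $G'$-module $U$ we have
\[ \Phi^i(J^\vee\otimes U\otimes\cJ_0)=H^i\big(X',\underline{J\otimes J^\vee\otimes U}\otimes\cE'(-D')\big).\]
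Let $J_1$ be the kernel of the surjection $J\otimes J^\vee\to\FF$, and put $W_j=W'\otimes J_1^{\otimes j}$. We have $\|W'\|=q\|W\|$. So Step 2 applies to $J^\vee\otimes W_j$ for $j<d$, and gives injections
\[ H^i\big(X',\underline{W_j}\otimes\cE'(-D')\big)\hookrightarrow H^{i+1}\big(X',\underline{W_{j+1}}\otimes\cE'(-D')\big)\]
for $i>0$. As before, it follows that $\underline{W'}\otimes\cE'(-D')$ is acyclic. This bundle is the twist of $\underline W\otimes\cE(-D)$ by an automorphism of $\FF$, which proves the theorem.
\end{proof}

\section{Vanishing on the integral models}

It is enough to prove the vanishing on the special fibers. The vanishing over $O$ and the lifting of sections then follow from cohomology and base change.

In both cases we take $X=\widetilde S_\FF/\cG_\FF^\circ$. By Lemma \ref{lem:group}, it is a finite \'etale cover of $\overline S_\FF$ of degree prime to $p$. So a bundle on $\overline S_\FF$ is acyclic if its pullback to $X$ is. The same lemma gives $|H_i|\leq4g/m$. Hence $|\End H_i|\leq16g^2/m$, and since $h\leq m$,
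\begin{equation}\label{eq:size}
|\Lie\cG_\FF|\leq\Big|\bigoplus_{i=1}^h\End H_i\Big|\leq16g^2 .
\end{equation}
We will check Hypothesis \ref{hyp} with $s=16g^2$. For trivial $W$, the bound of Theorem \ref{thm:main} is then $t\geq2304\,(mgd)^2$.

\subsection{Case of the parahoric models}

\begin{proof}[Proof of Theorem \ref{thm:par}]
Take $G=\cG^\circ_\FF$, $P=\widetilde S_\FF$, $M=\bM_\FF$ and $\cL=\lambda^2$. Part (1) of the hypothesis follows from (T3). Parts (3) and (4) follow from \eqref{eq:size} and Proposition \ref{prop:KS}.

For part (2), note that a dominant weight $\nu$ is a sum of $\|\nu\|$ dominant weights with coordinates in $\{0,\pm1\}$. For such a weight, $L_\nu$ is the determinant of a quotient of $\underline U$ on $Z$. Here $U$ is the sum of the standard representations of the factors of $\overline G$ and, for the general linear factors, of their duals. These simple modules are pairwise non-isomorphic. So $U$ is a quotient of $\bigoplus H_i$, by Lemma \ref{lem:group}. A quotient of $\bigoplus\underline{H_i}$ is filtered by quotients of the $\underline{H_i}$, and Corollary \ref{cor:H} shows that $L_\nu\otimes\lambda^2$ is nef.

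We apply Theorem \ref{thm:main} with $\kappa=0$, $t=2304\,(mgd)^2$ and $\mathcal N=\lambda^{k-2t}$.
\end{proof}

\subsection{Case of the Pappas-Rapoport models}

\begin{proof}[Proof of Theorem \ref{thm:PR}]
With the notation of Proposition \ref{prop:tower}, take
\[ G=\cG_\FF^\circ\times G_1,\qquad P=\widetilde S_\FF\times_{\bM_\FF}\widetilde\bM,\qquad\cL=\omega^\delta ,\]
and let $M$ be the product of the $M_a$.

The weight $\delta$ lies in $\mathcal C$, so $\cL$ is nef. With $c$ as in (T3), the weight $c'\delta-(c+j(\sigma))_\sigma$ also lies in $\mathcal C$ for $c'$ large. Together with (T3) and Proposition \ref{prop:nef}, this gives part (1).

For part (3), use the representation $H_1$ of $\cG_\FF$, the standard representations of the general linear factors of $G_1$, and the two representations of each $P_a$ on $E\oplus E^\vee$. A coordinate of $G_1$ contributes at most $16a$ or $2m$ to $|\bigoplus\End H_i|$, and both are at most $16g^2$. By Propositions \ref{prop:KS} and \ref{prop:tower}, the map $P\to M$ is smooth, and $\Omega$ has type $(U_1',U_1''\oplus(\Lie\cG_\FF)^\vee)$. Since $|U_1'|,|U_1''|\leq4m$, part (4) holds.

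Let us check part (2). Write $\nu=(\nu_0,\nu_1,\nu_2)$, where $\nu_0$ is a weight of $\cG^\circ_\FF$, $\nu_1$ corresponds to the $\cV_\sigma$, and $\nu_2$ corresponds to the bundles $\cF_2$ of the steps of type (AR). Put $x=\|\nu\|$. We have
\[ \cL=(\det\omega)^{2e}\otimes\cL_0^2,\qquad\text{where}\quad\cL_0=\bigotimes_\sigma(\det\cV_\sigma)^{e+2j(\sigma)} .\]
\begin{itemize}
\item The bundle $L_{\nu_0}\otimes(\det\omega)^{2x}$ is nef. This follows from the previous proof, since by Morita equivalence $U^{\oplus n}$ is a quotient of $H_1$.
\item The weight of $L_{\nu_1}\otimes\cL_0^x$ satisfies the first condition defining $\mathcal C$, and its coordinates lie between $(e+1)x$ and $(3e+1)x$. As $p\geq3$, it belongs to $\mathcal C$, so this bundle is nef.
\item At each step of type (AR), replace $\cF_1\subseteq\cF$ by $\cF_2\subseteq\cF$. This gives another filtration of $\omega$ by subbundles. The bundle $\det\cF_1\otimes(\det\cF_2)^{-1}=\det\cE[\pi]$ has trivial square, so the numerical class of $\cL_0$ does not change. The previous point, applied to this filtration, shows that $L_{\nu_2}\otimes\cL_0^x$ is nef.
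\end{itemize}
Hence $L_\nu\otimes\cL^x$ is nef.

Finally, write $\kappa=\kappa_0+N\delta$ with $\kappa_0\in\mathcal C$. Then $\omega^\kappa=\underline{\nabla(\kappa_0)}\otimes\cL^N$, and $L_{\kappa_0}$ is nef by Proposition \ref{prop:nef}. Theorem \ref{thm:main} applies.
\end{proof}

\section{The case of signature $(2,2)$}

We now prove Theorem \ref{thm:fail}. The variety $Y$ is attached to a hermitian space of rank $4$ over $F$, and we order the definite place first. It is smooth of relative dimension $4$, since the prime has type (AL). It is proper, since there is a definite place (\cite[Theorem 5.3.3.1]{Lan13}).

Let $\cV_1$ and $\cV_2$ be the two bundles $\cV_\sigma$ of rank $2$, and let $L=\det\cV_1\otimes\det\cV_2$. The Kodaira-Spencer map gives $\Omega^1_{Y/O}\simeq\cV_1\otimes\cV_2$. So the canonical bundle is $L^2$. Since both bundles have rank $2$, on $X=Y_\FF$ we have
\begin{equation}\label{eq:T}
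T_X=\cV_1^\vee\otimes\cV_2^\vee=\Omega^1_X\otimes L^{-1}.
\end{equation}
In this section $\Fr$ is the $p$-power Frobenius.

\subsection{The tangent bundle}

Put $\pi=\sqrt p$. Let $c:O_F\to\FF_p$ be the homomorphism for which $\omega_c=\cV_1$ has rank $2$. The corresponding summand $H$ of $H^1_{dR}(A)$ is locally free of rank $4$ over $\cO_X[\pi]/\pi^2$. We have $\cV_1\subseteq\pi H$, and the polarization identifies $\pi H/\cV_1$ with $\cV_2^\vee$. Put $\mathcal H=\pi^{-1}\cV_1/\cV_1$. There are exact sequences
\begin{gather}
0\longrightarrow\cV_1\longrightarrow\pi H\longrightarrow\cV_2^\vee\longrightarrow0,\label{eq:hodge}\\
0\longrightarrow\cV_2^\vee\longrightarrow\mathcal H\overset{\pi}{\longrightarrow}\cV_1\longrightarrow0.\label{eq:ext}
\end{gather}

\begin{lemm}\label{lem:frob}
We have $\Fr^*\mathcal H\simeq\pi H$, and the Chern classes of $\pi H$ vanish rationally. The bundles $L$, $\det\omega$ and $(\det\cV_1)^2$ are numerically equivalent, and ample.
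\end{lemm}

\begin{proof}
The Frobenius of $A$ gives an injection $\Fr^*(H/\cV_1)\to H$ with cokernel $\Fr^*\cV_1$. This cokernel is killed by $\pi$, so the image contains $\pi H=H[\pi]$. Taking the $\pi$-torsion gives $\Fr^*\mathcal H\simeq\pi H$. Hence $\mathrm{ch}_i(\pi H)=p^i\,\mathrm{ch}_i(\mathcal H)$. On the other hand $\mathrm{ch}_i(\pi H)=\mathrm{ch}_i(\mathcal H)$, by \eqref{eq:hodge} and \eqref{eq:ext}. So these classes vanish for $i>0$. The three line bundles differ by powers of $\det(\pi H)$, and $\det\omega$ is ample because $X$ is proper.
\end{proof}

\begin{prop}\label{prop:T}
We have $H^1(X,T_X)\neq0$ and $H^0(X,T_X)=0$.
\end{prop}

\begin{proof}
The sequence \eqref{eq:ext} defines a class in $H^1(X,T_X)$. Suppose that it splits, and pull back to a smooth projective curve with a nonconstant map to $X$. Let $\mu$ be the maximal slope of $\cV_1\oplus\cV_2^\vee$; it is positive since $\deg\cV_1>0$. By \eqref{eq:hodge}, the maximal slope of $\pi H$ is at most $\mu$. By Lemma \ref{lem:frob}, it is at least $p\mu$. This is a contradiction.

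For the second assertion we may assume that $X$ is connected. Let $Z$ be the bundle of flags in $\cV_1$ and $\cV_2$, which has dimension $6$. Let $x_1,x_2$ be the classes of the subline and the quotient line of $\cV_1$. Let $-x_4,-x_3$ be those of $\cV_2$. By \eqref{eq:T}, a nonzero section of $T_X$ makes the class $x_4-x_1$ effective.

The $x_i$ are the Chern roots of $\pi H$. By Lemma \ref{lem:frob}, their intersection numbers factor through the coinvariant algebra of $\mathfrak S_4$. So a monomial of degree $6$ integrates to $0$, unless its exponents are a permutation of $(3,2,1,0)$. In that case it integrates to $v=\int x_1^3x_2^2x_3$ times the sign of the permutation. As $L\equiv2(x_1+x_2)$ is ample,
\[ 0<\int(x_1+x_2)^4\,x_2\,(-x_3)=-4v+6v=2v .\]
Moreover $\int(x_4-x_1)\,x_2^3\,x_3^2=-2v$.

The bundle $\cV_1\oplus\cV_2$ is a quotient of $\omega$. So by Lemma \ref{lem:slope}, the classes $x_2+\eta L$ and $-x_3+\eta L$ are nef, where $\eta=1/(p-1)$. Expanding into monomials, we get
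\[ \int(x_4-x_1)(x_2+\eta L)^3(-x_3+\eta L)^2\leq-2v+2\big((1+4\eta)^5-1\big)v<0 .\]
Hence $x_4-x_1$ is not effective.
\end{proof}

\subsection{Forms which do not lift}

\begin{lemm}\label{lem:nakano}
We have $H^a(X,\Omega_X^b\otimes L^{-p})=0$ for $a<4$ and all $b$.
\end{lemm}

\begin{proof}
We use Theorem \ref{thm:main} for the torsor of bases of $\cV_1$ and $\cV_2$, under $G=\GL_2\times\GL_2$. Take for $M$ a point, and take $D=0$, $\cL=L^2$, $m=2$ and $d=s=4$. On a curve, Lemma \ref{lem:slope} shows that a quotient of $\cV_1\oplus\cV_2$ has degree at least $-\frac12\deg L$. So a subbundle has degree at most $\frac32\deg L$. This gives part (2) of Hypothesis \ref{hyp}, and the other parts are clear.

The bundle $\Omega_X^{4-b}$ is associated with a module of norm at most $2$. So $\Omega_X^{4-b}\otimes L^k$ is acyclic for $k\geq2\cdot288\cdot130=74880$, and in particular for $k=p$. We conclude by Serre duality.
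\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Consider the complex $\Fr_*\Omega_X^\bullet\otimes L^{-1}$. Its terms are the $\Fr_*(\Omega_X^b\otimes L^{-p})$. By Lemma \ref{lem:nakano}, its hypercohomology vanishes in degrees at most $3$. By the Cartier isomorphism, this hypercohomology is the abutment of a spectral sequence with
\[ E_2^{a,b}=H^a(X,\Omega^b_X\otimes L^{-1}).\]
It follows that $E_2^{0,0}=E_2^{1,0}=0$, that $d_2:E_2^{0,1}\to E_2^{2,0}$ is surjective, and that $d_2:E_2^{1,1}\to E_2^{3,0}$ is injective. By \eqref{eq:T} we have $E_2^{a,1}=H^a(X,T_X)$. Proposition \ref{prop:T} then gives $H^a(X,L^{-1})=0$ for $a\leq2$, and $H^3(X,L^{-1})\neq0$. By Serre duality,
\[ H^1(X,L^3)\neq0,\qquad H^i(X,L^3)=0\quad\text{for }i\geq2 .\]

The second statement gives $H^2(Y,L^3)=0$. Hence $H^1(Y,L^3)\otimes\FF=H^1(X,L^3)$ is nonzero. The bundle $L$ is ample on $Y$, so $H^1(Y,L^3)$ is a torsion module, by Kodaira vanishing on the generic fiber. Its submodule killed by the maximal ideal of $O$ is therefore nonzero. This submodule is the cokernel of $H^0(Y,L^3)\to H^0(X,L^3)$.
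\end{proof}

\begin{rema}
By \cite{DI}, it follows that $X$ does not lift to $W_2(\FF)$, although it lifts to $O$.
\end{rema}

\end{document}
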